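\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{times}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\fdim}{fdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title{Lower bounds for the universal TSP on doubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the doubling metric spaces on which the universal traveling salesman heuristic must lose a power of $\log n$ on $n$-point sets, even when $n$ is known in advance. The criterion is that some measure is almost preserved by two independent flows. If it holds, every linear order has competitive ratio at least $c\log n$, which is optimal, and at least $c'\sqrt{\log n}$ with $c'$ independent of the order. If it fails, then for every $n$ some order has ratio $(\log\log n)^{O(1)}$. This sharpens the bound $\sqrt{\log n/\log\log n}$ of Kravaris for the square, and extends it, for instance, to all groups of polynomial growth that are not virtually cyclic. The second alternative includes every metric space of Assouad dimension less than $2$. Both halves rest on one differentiation lemma for random chains of points.
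\end{abstract}

\maketitle

\section{Introduction.}

A courier who serves the same town every day can avoid all planning by numbering its addresses once, and then visiting each day's customers in increasing order. How much longer than necessary can the route be, and which feature of the town decides this? The question is known as the \textbf{universal traveling salesman problem}.

Let $(\M,d)$ be a metric space with a linear order $\leq$. For a finite set $S=\{s_1<\dots<s_n\}$, put
$$cost_{\leq}(S):=\sum_{i=1}^{n-1}d(s_i,s_{i+1}),$$
and let $tsp(S)$ be the length of a shortest path through $S$. The \textbf{competitive ratio functions} of the order and of the space are
$$\rho_n(\M,\leq):=\sup_{2\leq|S|\leq n}\frac{cost_{\leq}(S)}{tsp(S)},\qquad \rho_n(\M):=\inf_{\leq}\rho_n(\M,\leq).$$
In the second one, the order may depend on $n$.

Platzman and Bartholdi \cite{PB} ordered the unit square along a space-filling curve and obtained $\rho_n\lesssim\log n$. Bertsimas and Grigni \cite{BG} showed that this is sharp for that order, and predicted that no order does better.

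\begin{conjecture}[Bertsimas, Grigni]\label{conj}
Every linear order on $[0,1]^2$ satisfies $\rho_n([0,1]^2,\leq)\gtrsim\log n$.
\end{conjecture}

Hajiaghayi, Kleinberg and Leighton \cite{HKL} proved the lower bound $(\log n/\log\log n)^{1/6}$. Kravaris \cite{Kr} raised it to $(\log n/\log\log n)^{1/2}$, with a constant depending on the order, and asked what happens in spaces of fractal dimension between $1$ and $2$.

The logarithmic upper bound is not special to the square. It holds in every \textbf{doubling} space \cite{JLNRS,EM2}, that is, whenever each ball is covered by a bounded number of balls of half its radius. Our aim is to prove the lower bound in the same generality. This requires a hypothesis, since the real line has ratio $1$.

\begin{definition}
An \textbf{$(L,\eta)$-system of $k$ flows} on $\M$ consists of a scale $s>0$, an $L$-Lipschitz map $f:\M\to\real^k$, a finitely supported probability measure $\mu$, and random pairs $(x_i,y_i)$, $1\leq i\leq k$. We require that each $x_i$ and each $y_i$ has law $\mu$, and that for each $i$, with probability at least $1-\eta$,
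$$d(x_i,y_i)\leq s\qquad\text{and}\qquad|f(y_i)-f(x_i)-se_i|\leq\eta s.$$
Here $e_1,\dots,e_k$ is the standard basis. The \textbf{flow dimension} $\fdim\M$ is the supremum of those $k\geq0$ for which, for some $L$, such systems exist for every $\eta>0$.
\end{definition}

\begin{theorem}\label{main}
Let $\M$ be a doubling metric space with at least two points, and let $n\geq4$.
\begin{itemize}
\item[(A)] If $\fdim\M\geq2$, then every linear order on $\M$ satisfies
$$\rho_n(\M,\leq)\geq c\log n,$$
where $c>0$ depends only on $\M$ and $\leq$. Moreover $\rho_n(\M)\geq c'\sqrt{\log n}$, where $c'>0$ depends only on $\M$.
\item[(B)] If $\fdim\M\leq1$, then $\rho_n(\M)\leq C(\log\log n)^C$, where $C$ depends only on $\M$.
\end{itemize}
\end{theorem}

The first bound in (A) is optimal in every space to which it applies. Part (B) shows that the hypothesis of (A) is necessary for any bound of the form $\rho_n(\M)\gtrsim(\log n)^{\eps}$. In particular there is a gap: for a doubling space, $\rho_n(\M)$ is either $\gtrsim\sqrt{\log n}$ or at most a power of $\log\log n$.

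\begin{corollary}\label{cor}
The conclusions of \textup{(A)} hold for the unit square, for every Carnot group other than the line, and for every finitely generated group of polynomial growth that is not virtually cyclic. The conclusion of \textup{(B)} holds for every metric space of Assouad dimension less than $2$.
\end{corollary}

The case of the square is Conjecture \ref{conj}. The other cases do not reduce to it: the Heisenberg group, for example, contains no bi-Lipschitz copy of a square \cite{AK}. The last sentence of the corollary answers the question of \cite{Kr} for $\rho_n(\M)$ and the Assouad dimension, up to a power of $\log\log n$. Subsection \ref{open} says what we leave undecided.

\subsection{Related literature on the universal TSP}

Eades and Mestre \cite{EaM} proved Conjecture \ref{conj} for hierarchical orders. Christodoulou and Sgouritsa \cite{CS} found orders of the $N\times N$ grid with ratio $O(\log N/\log\log N)$, so knowing the size of the problem can help. Erschler and Mitrofanov studied both ratio functions as invariants of metric spaces. They proved that hyperbolic graphs of bounded degree have bounded ratio \cite{EM1}, and that each order on a doubling space has ratio either $O(\log n)$ or linear in $n$ \cite{EM2}. Theorem \ref{main} gives a gap at the other end of the range.

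Systems of flows are a finite analogue of independent Alberti representations \cite{Ba1}, whose number is likewise bounded by the Assouad dimension \cite{Sc}. The principle that a shortage of such representations produces a tangent field is due to Alberti, Cs\"ornyei and Preiss \cite{ACP} and to Bate \cite{Ba2}. David, Eriksson-Bique and Schul \cite{DES} construct coarse tangent fields for doubling subsets of Hilbert space. Our Lemmas \ref{tangent} and \ref{marking} are finite versions of this principle, proved directly.

\subsection{Discussion on the proof and the new insight}

As in \cite{BG,HKL,Kr}, the lower bound comes from \textbf{backtracks} of the order along a random line, summed over many scales. Here the lines are trajectories of the flows. If backtracks are rare, the order orients most lines. The planar arguments now use the geometry of crossing lines to find a zig-zag, and this geometry is missing in a general space.

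We use \textbf{flux} instead. The rate at which lines of direction $v$ climb through the order is a linear function of $v$, so it nearly vanishes for some $v$. An oriented line, however, must climb or descend at a definite rate. The only escape is that rising and falling lines of the same direction cancel. Such lines would form an additional independent flow, so we exclude them by starting with as many flows as possible. Good scales are found by pigeonholing, as is usual in quantitative differentiation; compare the study of almost monotone sets in \cite{CKN}.

For (B) we order the space locally by a distance function $g$. This works along curves on which $g$ is steep. When there are no two flows, a single set can mark most of every shallow curve and little of every steep one. We count the marks over successive scales, as in the cumulative sum test of Page \cite{Pa}, and replace $g$ when the count reaches about $\log\log n$. The replacements are organized as in a corona decomposition \cite{DS}. The same count also pays for the rounding errors that arise when orders at different scales are combined.

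\section{Overview of the proof}

Throughout, $\M$ is doubling and constants may depend on $\M$. Logarithms are in base $2$. We write $B(E,r)$ for the closed $r$-neighborhood of $E$; when we work in a finite set $Y\subset\M$, neighborhoods are taken in $Y$. An $r$-net is a maximal $r$-separated set.

Doubling means that for some $D$, every $r$-separated subset of a ball of radius $R\geq r$ has $O((R/r)^D)$ points. The infimum of such $D$ is the \textbf{Assouad dimension}. By greedy coloring, an $r$-net splits into $O((R/r)^D)$ sets, each $R$-separated. We also use the following standard partitions (see \cite{GKL}).

\begin{lemma}[Random partitions]\label{partitions}
Let $Y\subset\M$ be finite and let $R_0,\dots,R_J>0$ satisfy $R_{i+1}\geq2R_i$. There are random partitions $\PP_0,\dots,\PP_J$ of $Y$, each refining the next, such that the cells of $\PP_i$ have diameter at most $R_i$, and $\PP_i$ cuts any given ball of radius $r$ with probability $O(r/R_i)$.
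\end{lemma}

\begin{proof}
For one scale $R$, take an $R/4$-net and a uniform radius in $[R/4,R/2]$. Assign each point to the first net point within this radius. If $r\leq R$, then $B(x,r)$ is cut only when the radius is within $r$ of the distance from $x$ to one of $O(1)$ net points. Do this at every scale, and refine each partition by all the coarser ones.
\end{proof}

We write $\PP_i(x)$ for the cell containing $x$.

\begin{lemma}[Flows in all directions]\label{directions}
The number $k=\fdim\M$ is at most the Assouad dimension. If $k\geq1$, there is an integer $L$ with the following property. For every finite symmetric set $\mathcal V$ of unit vectors in $\real^k$ and every $\eta>0$, there are $s>0$, an $L/2$-Lipschitz map $f:\M\to\real^k$, a finitely supported probability measure $\mu$, and Markov kernels $(P_v)_{v\in\mathcal V}$ preserving $\mu$, such that $P_{-v}$ is the time reversal of $P_v$, and a stationary $P_v$-step $(x,y)$ satisfies
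\begin{equation}\label{correct}
d(x,y)\leq s,\qquad|f(y)-f(x)-sv|\leq\eta s
\end{equation}
with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Take an $(L_0,\eta_0)$-system of $k$ flows, with scale $s_0$ and map $f_0$. Its pairs and their reversals give kernels for the steps $\pm e_i$, which we can compose along any lattice path. Fix $q$ and let $\eta_0$ be very small. Then there is one starting point from which, for each point of $\{0,\dots,q\}^k$, a shortest lattice path to that point can be followed without a failed step. The endpoints are $s_0/(2L_0)$-separated and lie in a ball of radius $kqs_0$. So $q^k=O(q^D)$ for all $q$, and $k\leq D$.

To define $P_v$, round the coordinates of $qv$ towards zero and compose along a shortest lattice path to the result, using the reversed path for $-v$. Put $s=kqs_0$ and $f=kf_0$, with $q$ large and then $\eta_0$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} from Theorem \ref{main}]
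For the square, let $\mu$ be uniform on a fine grid and use its two cyclic shifts. A group of polynomial growth has a nilpotent subgroup $H$ of finite index \cite{Gr}, and $H$ maps onto $\z^2$ unless it is virtually cyclic. In a Carnot group, let $H$ be generated by two independent horizontal elements. In both cases the space is doubling, $H$ is amenable, and there is a Lipschitz homomorphism $f:H\to\z^2$ with $f(a_i)=e_i$ for some $a_1,a_2\in H$. Extend $f$ to a Lipschitz map on the whole space and multiply it by $s=\max_id(1,a_i)$. Let $\mu$ be uniform on a F\o lner set, and use the pairs $(x,xa_i)$, corrected on an event of small probability to have the right law. The last assertion follows from Lemma \ref{directions}.
\end{proof}

Section \ref{sec:tangent} proves the differentiation lemma. The proof then splits into two cases.

\textbf{CASE A: there are two flows.} Section \ref{sec:backtracks} converts backtracks into cost and proves the bound $\sqrt{\log n}$. Section \ref{sec:line} proves the bound $\log n$.

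\textbf{CASE B: there are not.} Section \ref{sec:marking} finds the marked sets, Section \ref{sec:order} builds the order, and Section \ref{sec:analysis} bounds its ratio.

\section{A random chain must have a tangent field}\label{sec:tangent}

\begin{lemma}[Tangent field]\label{tangent}
Let $k=\fdim\M$. For all $N$ and $\eps>0$ there is $m$ with the following property. Let $Y\subset\M$ be finite, let $f:Y\to\real^N$ have $1$-Lipschitz coordinates, and let $x_0,\dots,x_{2^m}$ be a random sequence in $Y$ with steps of length at most $s$. Then there are a power of two $h\leq2^m$ and subspaces $V(y)\subset\real^N$, $y\in Y$, of dimension at most $k$, such that with probability at least $1-\eps$,
$$V\text{ is constant on }B(x_U,10hs),\qquad\dist\Big(\frac{f(x_{U+h})-f(x_U)}{hs},V(x_U)\Big)\leq\eps.$$
Here $U$ is an independent uniform multiple of $h$ in $[0,2^m)$.
\end{lemma}

\begin{proof}
\textbf{Velocities of one measure.} Let $0<\eta<\eps/4$. Given a probability measure $\nu$ on $Y$ and $s'>0$, call $w\in[-1,1]^N$ a \emph{velocity} of $(\nu,s')$ if there is a random pair $(x,y)$, with both marginals within $\eta$ of $\nu$ in total variation, such that with probability at least $1-\eta$,
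\begin{equation}\label{velocity}
d(x,y)\leq2s',\qquad|f(y)-f(x)-s'w|\leq\eta s'.
\end{equation}
We claim that if $\eta=\eta(\M,N,\eps)$ is small, then all velocities of $(\nu,s')$ lie within $\eps/2$ of one subspace of dimension at most $k$.

Otherwise there are velocities $w_1,\dots,w_{k+1}$, each at distance more than $\eps/2$ from the span of the previous ones. So there is a linear map $A$ with $Aw_i=e_i$, whose norm is bounded in terms of $N$ and $\eps$. Correct each pair on an event of probability at most $2\eta$ so that its marginals equal $\nu$, and extend $f$ to $\M$. With the map $2Af$ and the scale $2s'$, we get a $(C,C\eta)$-system of $k+1$ flows, where $C=C(N,\eps)$. This is impossible for small $\eta$.

\textbf{Choosing the scales.} Let $W$ be an $\eta/2$-net of $[-1,1]^N$. Take $\delta>0$ small, a power of two $G\geq1/\delta$, and an integer $J\geq|W|/\delta^2$. Constants in $O(\cdot)$ may depend on $N$.

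Let $\sigma_h$ be the increment of $f$, divided by $hs$, over the dyadic block of length $h$ that contains a uniform time. As $h$ decreases, these vectors form a bounded martingale. By orthogonality of its increments, if $m$ is large there is $h$ with
$$H:=hG^{2J+1}\leq2^m,\qquad\e|\sigma_h-\sigma_H|\leq\delta.$$
Let $U$ be the start of the $h$-block, and let $Z$ be a point of $W$ nearest to $\sigma_H$.

Apply Lemma \ref{partitions} with $R_i=hsG^{2i}$. The conditional laws of $Z$ given $\PP_i(x_U)$ also form a martingale. Hence for some $i<J$, the laws given $\PP_i(x_U)$ and given $\PP_{i+1}(x_U)$ are at expected $\ell_1$ distance at most $\sqrt{|W|/J}\leq\delta$. Put $h'=hG^{2i+1}$ and $s'=h's$. Fix partitions for which this expected distance is $O(\delta)$, and for which $\PP_{i+1}$ cuts $B(x_U,10s')$ with probability $O(\delta)$.

\textbf{Most slopes are velocities.} Let $\bar x$ denote a fixed representative of the cell $\PP_i(x)$. Put $Q=\PP_{i+1}(x_U)$, and let $\nu_Q$ be the law of $\bar x_U$ given $Q$. Let $U'=U+h'$, reduced cyclically within the $H$-block of $U$. Consider the pair $(\bar x_U,\bar x_{U'})$ conditioned on $(Q,Z)$.

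By Bayes' rule, the expected $\ell_1$ distance between its first marginal and $\nu_Q$ equals the expected distance above, so it is $O(\delta)$. The same bound holds for the second marginal, because $(x_{U'},Z)$ has the same law as $(x_U,Z)$, and $x_{U'}\in Q$ with probability $1-O(\delta)$.

With probability at least $1-\delta$ we have $U'=U+h'$. In that case $(f(x_{U'})-f(x_U))/s'$ is an average of slopes of $h$-blocks inside the same $H$-block, and each of them differs from $\sigma_H$ by at most $\delta$ in expectation. Passing to representatives moves points by at most $\delta s'$. So the pair satisfies \eqref{velocity} with $w=Z$, with probability $1-O(\delta/\eta)$.

By Markov's inequality, $Z$ is a velocity of $(\nu_Q,s')$ with probability $1-O(\delta/\eta^2)$. On each cell $Q$, let $V$ be the subspace given by the claim. Since $|\sigma_h-Z|\leq|\sigma_h-\sigma_H|+\eta/2$, the lemma follows when $\delta$ is small.
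\end{proof}

\section{Analyzing backtracks at many scales}\label{sec:backtracks}

In this section and the next, $\fdim\M\geq2$, an order is fixed, and $\rho_n=\rho_n(\M,\leq)$. Whenever we use Lemma \ref{directions}, we rescale so that $s=1$ and put $Y=\operatorname{supp}\mu$.

Let $y_0,\dots,y_N$ be a sequence in a finite set $Y$, and fix a \textbf{tolerance} $\tau\geq0$. For a divisor $h$ of $N$, the $b$-th \textbf{$h$-block} is $\{y_u:bh\leq u\leq(b+1)h\}$. Its \textbf{minimum} $m_b$ is the smallest point of $Y$ within distance $\tau h$ of it. A \textbf{backtrack} at scale $h$ is a triple $m_{b-1},m_b,m_{b+1}$ that is not strictly monotone. Let $t_h$ be the number of them. The next lemma is a version of the charging argument of \cite{HKL,Kr} that needs no gaps between the scales.

\begin{lemma}[Charging argument]\label{charging}
Suppose that $|u-u'|/L\leq d(y_u,y_{u'})\leq|u-u'|$ for all $u,u'$. Let $\mathcal H$ be a set of divisors of $N$, any two differing by a factor of at least $2$. If $\tau\leq\min\{1/|\mathcal H|,1/(10L)\}$ and $n=2N/\min\mathcal H$, then
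$$\sum_{h\in\mathcal H}h\,t_h=O(LN\rho_n).$$
\end{lemma}

\begin{proof}
Call $b$ a \emph{valley} if $m_b\leq m_{b-1}$ and $m_b\leq m_{b+1}$, and let $n_h$ count the valleys at scale $h$. Along a run of indices without valleys, once the minima fail to increase they decrease strictly. Such a run contains at most two backtracks, so $t_h\leq3n_h+2$.

Let $S$ be the set of minima of valleys at all scales in $\mathcal H$, so that $|S|\leq n$. For $p\in S$, let $h(p)$ be the largest scale at which $p$ occurs, and put $\Sigma=\sum_{p\in S}h(p)$. A point is the minimum of at most two blocks at each scale, so $\sum_hhn_h\leq4\Sigma$. Also $\Sigma\leq|\mathcal H|N$. Following the sequence with a detour to each point of $S$ gives $tsp(S)\leq N+2\tau\Sigma\leq3N$.

Let $p'$ be the predecessor of $p$ in $S$. Suppose that $h(p')\leq h(p)$ and $d(p,p')\leq h(p)/(2L)$. Then $p'$ is within $\tau h(p)$ of the block of $p$ or of an adjacent block, which contradicts the valley property. Hence in every case
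$$h(p)\leq2L\,d(p,p')+h(p')/2.$$
Summing, and bounding $h(p)$ by $N$ for the first point, we get $\Sigma\leq2N+4L\,cost_{\leq}(S)\leq2N+12LN\rho_n$.
\end{proof}

For the bound that is uniform in the order, we use a curve that bends by about $T^{-1/2}$ at each of $T$ scales. As in Jones's traveling salesman theorem \cite{Jo}, this costs only a constant factor in length.

\begin{proposition}\label{uniform}
We have $\rho_n\geq c'\sqrt{\log n}$, where $c'>0$ depends only on $\M$.
\end{proposition}

\begin{proof}
Let $T\geq2$, let $q$ be the least odd integer above $10^4\sqrt T$, and put $a=\pi/q$. Apply Lemma \ref{directions} to the unit vectors in the plane of $e_1,e_2$ whose angles are multiples of $a$. Define words in these angles by $w_0(\theta)=\theta$ and
$$w_{t+1}(\theta)=w_t(\theta)\,w_t(\theta+a)\,w_t(\theta-a)\,w_t(\theta-a)\,w_t(\theta+a)\,w_t(\theta).$$
The \emph{walk} of a word starts from $\mu$ and applies the corresponding kernels in turn. Since $w_t(\theta)$ is a palindrome, the time reversal of its walk is the walk of $w_t(\theta+\pi)$.

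For $t\leq T$, the unit vectors of $w_t(\theta)$ sum to a vector of angle $\theta$ and length $(2+4\cos a)^t\geq6^t/2$. The word $w_T(\theta)$ is a concatenation of words $w_t(\theta')$, whose consecutive angles differ by at most $2a$. A subword of length $l\in[6^{t+2},6^{t+3})$ consists of at most $216$ of these and at most $2\cdot6^t$ other letters. Projecting on the direction of one of them, we see that its sum has length at least $l/3$. This is also clear for $l<36$. So if all steps satisfy \eqref{correct} and $\eta$ is small, the walk of $w_T(\theta)$ satisfies the hypothesis of Lemma \ref{charging} with constant $2L$. We take $N=6^T$ and $\tau=0$.

Fix $1\leq t<T$. Call a walk of $6^t$ steps \emph{rising} or \emph{falling} if the minima of its six $6^{t-1}$-blocks strictly increase or strictly decrease. From a common point of law $\mu$, run conditionally independent walks of the words $w_t(\theta+i(\pi+a))$, for $i\in\z/q$. This is well defined because $q(\pi+a)$ is a multiple of $2\pi$. Rising and falling cannot alternate around a cycle of odd length. So for some $i$, the reversal of walk $i$ followed by walk $i+1$ has a backtrack at scale $6^{t-1}$. Thus for uniform $\theta$, the walk of $w_t(\theta)w_t(\theta+a)$ has such a backtrack with probability at least $1/q$.

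For uniform $\theta$, the word $w_T(\theta)$ contains $6^{T-t-1}$ disjoint pairs of this form, each with a uniform angle. Therefore, with $\mathcal H=\{1,6,\dots,6^{T-2}\}$,
$$\e\sum_{h\in\mathcal H}h\,t_h\geq\frac{(T-1)N}{36q}.$$
Letting $\eta\to0$, Lemma \ref{charging} gives $\rho_{2\cdot6^T}\gtrsim\sqrt T$. Finally, $\rho_n$ is non-decreasing and at least $1$.
\end{proof}

\section{Taking a random line and computing its flux}\label{sec:line}

\begin{proposition}\label{linear}
We have $\liminf_{n\to\infty}\rho_n/\log n>0$.
\end{proposition}

Suppose that the lower limit is $0$. Let $k=\fdim\M\geq2$, and let $L$ be as in Lemma \ref{directions}.

\textbf{Step 1: ranks.} There is $K$ such that, for every $r$, every finite set of diameter at most $40L^2r$ has a \textbf{rank function}: a non-decreasing map $\phi$ into $\{1,\dots,K\}$ whose level sets have diameter at most $r$.

This is the snake argument of \cite{EM2}. Scan the set in increasing order, and open a new class when the current point is farther than $r/2$ from the first point of the current class. The first points form an increasing sequence with steps longer than $r/2$. Cover the set by pieces of diameter $r/n$, whose number is bounded in terms of $n$. If there are too many classes, then $n$ disjoint steps go between the same two pieces. Their $2n$ endpoints have cost at least $nr/2$ and a path of length $O(r)$. So if no $K$ existed, we would have $\rho_{2n}\gtrsim n$ for all $n$.

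Constants in this section depend only on $\M$, $L$ and $K$. We choose a large integer $q$, then a small $\eps$, then a large integer $M$, and finally $\eta$.

\textbf{Step 2: lines.} Let $\mathcal V$ consist of the vectors $\pm e_1,\dots,\pm e_k$ and the unit vectors in the plane of $e_1,e_2$ whose angles are multiples of $\pi/q$. Apply Lemma \ref{directions}. The \textbf{$v$-line} is the stationary Markov chain $(x_u)$ with kernel $P_v$. We use at most $2^{3M}$ steps of it. We take $\eta$ so small that the event that some step violates \eqref{correct} affects no estimate below, and we ignore this event. Then
$$|u-u'|/L\leq d(x_u,x_{u'})\leq|u-u'|.$$

Let $\beta(h,\tau)$ be the probability that three consecutive $h$-blocks of the $v$-line form a backtrack with tolerance $\tau$, summed over $v$. Let $\mathcal H$ consist of $T\geq10L$ consecutive powers of two, and take $N=4\max\mathcal H$. Lemma \ref{charging} gives $\sum_{h\in\mathcal H}\beta(h,1/T)=O(q\rho_{2^{T+2}})$. Hence for every $\kappa>0$ there is $T=T(\kappa)$, independent of $M$ and $\eta$, such that
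\begin{equation}\label{rare}
\beta(h,1/T)\text{ has average at most }\kappa\text{ over any }T\text{ consecutive scales.}
\end{equation}

\textbf{Step 3: choosing the scales.} For each power of two $r$, choose a $100L^2r$-separated set $Z_r\subset Y$ with $\mu(B(Z_r,r))\gtrsim1$. One color class of an $r$-net will do. Fix a rank function $\phi$ on each ball $B(z,20L^2r)$, $z\in Z_r$. For $\alpha\leq1$ put
$$\phi_{r,\alpha}(x)=\min_{B(x,\alpha r)}\phi\quad\text{if }x\in B(Z_r,10L^2r),\qquad\phi_{r,\alpha}(x)=0\quad\text{otherwise.}$$
This is an integer in $[0,K]$, non-increasing in $\alpha$.

Let $m$ be given by Lemma \ref{tangent} for dimension $k+1$ and error $\eps$, and let $J=\lceil\eps^{-2}\rceil$. Put $\alpha_0=\eps$. Given $\alpha_l$, choose a power of two $G_l\geq2^{m+1}/\alpha_l$, and put
$$T_l=T(\eps G_l^{-2J-1}),\qquad\alpha_{l+1}=G_l^{-2J}/T_l.$$
Take $M$ much larger than all these parameters for $l\leq1/\eps$. By monotonicity in $\alpha$, there is $l\leq1/\eps$ such that $\mu\{\phi_{r,\alpha_l}\neq\phi_{r,\alpha_{l+1}}\}$ has average at most $K\eps$ over $r=2,4,\dots,2^{2M}$. Write $\alpha,\alpha',G,T$ for $\alpha_l,\alpha_{l+1},G_l,T_l$.

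Choose $h_0\in\{2,4,\dots,2^M\}$ and $i\in\{0,\dots,J-1\}$ uniformly. Take the partitions of Lemma \ref{partitions} for the scales $h_0,h_0G^2,\dots,h_0G^{2J}$, and put
$$r=h_0G^{2i+1},\qquad H=h_0G^{2J+1}.$$
Consider $H$ steps of the $v$-line and a uniform time $U$ among them. Its \textbf{orientation} $\sigma$ is $+1$ or $-1$ if the minima of its $h_0$-blocks, with tolerance $1/T$, strictly increase or strictly decrease. Otherwise $\sigma=0$. On average over our choices, each of the following is $O(\eps)$:
\begin{enumerate}
\item[(i)] $\p(\sigma=0)$, by \eqref{rare} and a union bound;
\item[(ii)] $\mu\{\phi_{r,\alpha}\neq\phi_{r,\alpha'}\}$;
\item[(iii)] $\e\big|\e[\sigma\mid\PP_i(x_U)]-\e[\sigma\mid\PP_{i+1}(x_U)]\big|$, by orthogonality of martingale increments;
\item[(iv)] the measure of the set of $x$ for which $\PP_i$ cuts $B(x,\alpha'r)$ or $\PP_{i+1}$ cuts $B(x,40L^2r)$.
\end{enumerate}
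Fix $h_0$, $i$ and the partitions so that all of them are $O(q\eps)$ for every $v\in\mathcal V$.

\textbf{Step 4: the flux is linear.} Define a $1$-Lipschitz cutoff by
$$\chi(x)=\min\{r,\ \max\{0,5Lr-d(x,Z_r)\}\}.$$
Apply Lemma \ref{tangent} to the map $(f/L,\chi)$ and to a line of uniformly random direction, sampled at every $h_0G^{2i}$-th step. We get a field $V$ and a time step $h$ with $h_0G^{2i}\leq h\leq r$. Put $\chi'(u)=(\chi(x_{u+h})-\chi(x_u))/h$. By stationarity, for every $v$ and $u$, with probability $1-O(q\eps)$ the field $V$ is constant on $\PP_i(x_u)$, and $(v/L,\chi'(u))$ is within $2\eps$ of $V(x_u)$.

All lines have the same marginal $\mu$. So, outside a set of cells of $\PP_i$ of measure $O(q\eps)$, the space $V$ is constant on the cell and passes within $2\eps$ of vectors $(e_1/L,a_1),\dots,(e_k/L,a_k)$ with $|a_1|,\dots,|a_k|\leq1$. \emph{Since $\dim V\leq k$, the nearby vectors of $V$ form a basis of it.} This is where we use that $k$ is maximal. Put $a=(a_1,\dots,a_k)$ on these cells and $a=0$ elsewhere. Expanding in this basis, we get, with probability $1-O(q\eps)$,
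\begin{equation}\label{gradient}
\chi'(u)=\langle a(x_u),v\rangle+O(\eps).
\end{equation}
Define the \textbf{flux vector} by $F(x)=-a(x)\min_{\PP_i(x)}\phi$ on the cells that meet $B(Z_r,6Lr)$, and by $F=0$ elsewhere. It is bounded, constant on the cells of $\PP_i$, and independent of $v$.

\textbf{Step 5: an oriented line has positive flux.} For $z\in Z_r$, let $D_z$ be the smallest interval containing the times at which the line is in $B(z,7Lr)$. It has length at most $14L^2r$, and during $D_z$ the line stays in $B(z,14L^2r)$. In particular these intervals are disjoint. For $u\in D_z$, let $\psi(u)$ be the rank of the minimum of the $h_0$-block numbered $\lfloor u/h_0\rfloor$. Put $\psi=0$ at all other times.

Suppose that $\sigma\neq0$ and that $D_z$ is at distance more than $r$ from $0$ and $H$. Then $\sigma\psi$ is non-decreasing on $D_z$. If $u\in D_z$ and $\chi(x_u)>0$, then $u\pm h\in D_z$. Summation by parts gives
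$$-\sigma\sum_{u\in D_z}\psi(u)\chi'(u)=\sum_{u\in D_z}\chi(x_u)\,\frac{\sigma(\psi(u)-\psi(u-h))}{h},$$
and all terms on the right are non-negative.

Suppose that $x_{u_0}\in B(z,r)$. Then $\chi(x_u)=r$ for $|u-u_0|\leq3Lr$. The block minima at times $u_0\pm2Lr$ are more than $r$ apart, so their ranks differ. Hence the sum is at least $r$. There are at most $3Lr$ such times $u_0$, so in all cases the sum is at least their number divided by $3L$.

Let $W$ be a union of cells of $\PP_{i+1}$. Sum over those $z$ with $B(z,14L^2r)\subset W$, and use (i), (iv) and $r/H\leq\eps$. We obtain
$$\e\big[-\sigma\psi(U)\chi'(U)1_W(x_U)\big]\geq\frac{\mu(W\cap B(Z_r,r))}{3L}-O(q\eps).$$
If $x_U\in B(Z_r,6Lr)$ and the ball $B(x_U,\alpha'r)$ is not cut, then both $\psi(U)$ and $\min_{\PP_i(x_U)}\phi$ lie between $\phi_{r,\alpha}(x_U)$ and $\phi_{r,\alpha'}(x_U)$. If $x_U\notin B(Z_r,6Lr)$, then $\chi'(U)=0$. So by (ii), (iv) and \eqref{gradient}, we may replace $-\psi(U)\chi'(U)$ by $\langle F(x_U),v\rangle$, at a cost of $O(q\eps)$.

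\textbf{Step 6: the contradiction.} Since $F1_W$ is constant on the cells of $\PP_i$, we may replace $\sigma$ by $\e[\sigma\mid\PP_i(x_U)]$. By (iii), we may then replace this by $\e[\sigma\mid\PP_{i+1}(x_U)]$. After that we may replace $F$ by its $\mu$-average $\bar F$ over the cells of $\PP_{i+1}$. As $|\sigma|\leq1$, we get, for every $v$ and $W$,
$$\int_W|\langle\bar F,v\rangle|\,d\mu\geq\frac{\mu(W\cap B(Z_r,r))}{3L}-O(q\eps).$$
Each cell of $\PP_{i+1}$ has a direction $v\in\mathcal V$ with $|\langle\bar F,v\rangle|=O(1/q)$. Group the cells by this direction and add the inequalities. The result is
$$\mu(B(Z_r,r))=O(1/q+q^2\eps),$$
which is false for large $q$ and small $\eps$. This proves Proposition \ref{linear} and completes \textbf{CASE A}.

\section{Separating steep chains from shallow chains}\label{sec:marking}

From now on $\fdim\M\leq1$. A \textbf{chain} is a sequence $y_0,\dots,y_l$, with steps $d_u=d(y_u,y_{u+1})$ and length $\ell=\sum_ud_u$. It is \textbf{$\xi$-straight for $g$, with slope $\theta$}, if
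$$d(y_0,y_l)\geq(1-\xi)\ell\qquad\text{and}\qquad\sum_u|g(y_{u+1})-g(y_u)-\theta d_u|\leq\xi\ell.$$
A \textbf{random point} of the chain is $y_u$, chosen with probability $d_u/\ell$.

\begin{lemma}[Marking]\label{marking}
There are $\xi,\delta>0$ with the following property. For every finite $Y\subset\M$, every $1$-Lipschitz $g:Y\to\real$ and every $r>0$, there is a set $A\subset Y$ as follows. Take any chain in $Y$ with steps at most $\delta r$ and length at least $r$ that is $\xi$-straight for $g$ with slope $\theta$. Then with probability at least $0.9$, its random point $y$ satisfies
$$B(y,\delta r)\cap A=\emptyset\ \text{ if }|\theta|\geq\tfrac12,\qquad B(y,\delta r)\subset A\ \text{ if }|\theta|\leq\tfrac1{10}.$$
\end{lemma}

\begin{proof}
It suffices to find, for each finitely supported distribution on such chains, a set whose overall failure probability is at most $1/20$. Indeed, $Y$ has finitely many subsets, so the minimax theorem then gives a random set $A'$ with failure probability at most $1/20$ for every chain. Let $A=\{y:\p(y\in A')\geq1/2\}$. Wherever $A$ fails, $A'$ fails with probability at least $1/2$. So $A$ is as required.

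Let $\xi$ be a small absolute constant and put $r'=\xi r$. Split a $\xi r'$-net of $Y$ into $10r'$-separated sets $Z_1,\dots,Z_N$, with $N$ bounded in terms of $\xi$. Put
$$f=(g,d(\cdot,Z_1),\dots,d(\cdot,Z_N)).$$
Let $m$ be given by Lemma \ref{tangent} for error $1/100$, and let $\delta=\xi^22^{-m}$.

Draw a chain from the distribution. For $t\in[0,\ell]$, let $y(t)$ be the last point reached by arclength $t$. Choose $t_0$ uniformly in $[0,\ell-r']$, and put $x_u=y(t_0+ur'2^{-m})$ for $0\leq u\leq2^m$. The steps of this sequence are at most $s=(1+\xi)r'2^{-m}$. Lemma \ref{tangent} gives $h$ and a field $V$ of subspaces of dimension at most $1$. Let $\sigma=(f(x_{U+h})-f(x_U))/(hs)$. The constants in $O(\xi)$ below are absolute.

For each offset, consecutive windows of length $r'$ cover all but $2r'$ of the chain. By the triangle inequality, $\e\,d(x_0,x_{2^m})\geq(1-O(\xi))r'$. Let $z$ be a net point nearest to $x_0$. The coordinate of $f$ belonging to its class equals $d(\cdot,z)$ on the window, so this coordinate of $\sigma$ has mean $1-O(\xi)$. All coordinates of $\sigma$ lie in $[-1,1]$. Hence $\|\sigma\|_\infty\in[0.9,1]$ with probability $1-O(\xi)$.

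Each step of the chain lies between $x_U$ and $x_{U+h}$ with probability at most $hs/(\ell-r')$. So straightness gives $\e|\sigma_1-\theta|=O(\xi)$, where $\sigma_1$ is the coordinate of $g$.

Mark $y$ if $V(y)$ is spanned by a vector $v$ with $|v_1|\leq\|v\|_\infty/4$. Then with probability at least $0.99-O(\xi)$, the whole ball $B(x_U,10hs)$ is unmarked if $|\theta|\geq1/2$, and marked if $|\theta|\leq1/10$. Finally, let $t$ be uniform between the times defining $x_U$ and $x_{U+h}$. This ball contains $B(y(t),\delta r)$, and the law of $t$ is within $O(\xi)$ of uniform on $[0,\ell]$. So the failure probability is at most $0.01+O(\xi)\leq1/20$.
\end{proof}

\section{Constructing the order}\label{sec:order}

Fix $n$. By compactness (see \cite{EM1}), it suffices to order each finite $Y\subset\M$, with a bound independent of $Y$. Put $T=\log n+7$. Choose an integer $j=O(\log\log n)$, larger than a suitable constant depending on $\M$, such that
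$$T2^{-j/2}\leq1/10.$$
We write $\poly$ for any quantity bounded by $j^C$, with $C$ depending only on $\M$. \textbf{Level} $t\in\z$ has scale $r_t=j^{-10t}$. Let $N_t$ be an $r_t$-net of $Y$, and let $p_t(x)\in N_t$ be a point nearest to $x$.

\textbf{Guides and scores.} A \textbf{guide} is a pair $(q,b)$ with $q\in N_b$. We denote it by its function $g=d(\cdot,q)$, and call $b$ its birth level. Let $A^g_{t+1}$ be the set given by Lemma \ref{marking} for $g$ and $r_t$. Define the \textbf{score} by $c^g_t=0$ for $t\leq b$, and for $t\geq b$ by
$$c^g_{t+1}(x)=\max\Big\{0,\ \max_{B(x,j^5r_t)}c^g_t\pm1\Big\},$$
with sign $+$ if $x\in A^g_{t+1}$ and sign $-$ otherwise. The guide is alive at level $t$ on the set
$$F^g_t=\{x\in B(q,r_{b-1}):\ c^g_{t'}\leq j\text{ on }B(x,j^5r_{t'})\text{ for all }t'\leq t\}.$$
These sets decrease with $t$. The function $\lambda^g(x)=\inf_t(r_t+d(x,F^g_t))$ is $1$-Lipschitz, and records the scale at which $g$ dies near $x$. Note that $\lambda^g(x)\leq r_t$ implies $d(x,F^g_t)\leq r_t$.

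\textbf{Generations.} Generation $0$ consists of one guide with $r_b>\diam Y$. Let $\lambda_i$ be the minimum of $\lambda^g$ over generation $i$. Generation $i+1$ consists of all guides $(q,b)$ with $r_{b-2}\leq\lambda_i(q)\leq r_{b-5}$. Each generation is finite. Directly from the definitions,
\begin{equation}\label{birth}
\begin{gathered}
\text{if }r_{b-3}<\lambda_i(x)\leq2r_{b-4},\text{ then }(p_b(x),b)\text{ is in generation }i+1,\\
\text{and }\lambda_{i+1}(x)\leq r_b.
\end{gathered}
\end{equation}
In particular $\inf_i\lambda_i(x)=0$.

\textbf{Ownership.} List the guides generation by generation. A guide \textbf{claims} $x$ at level $t$ if $t\geq b$ and $d(x,F^g_t)\leq j^5r_t$. In this case
\begin{equation}\label{claim}
c^g_t(x)\leq j\qquad\text{and}\qquad\lambda^g(x)\leq2j^5r_t.
\end{equation}
The first guide that claims $x$ at level $t$ \textbf{owns} it at that level. Let $U^g_t$ be the set of points $x$ owned by $g$ at level $t$ such that
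$$\dist(g(x),r_{t-1}\z)>j^4r_t\qquad\text{or}\qquad B(x,j^3r_{t-1})\subset U^g_{t-1}.$$
In words, newly acquired territory is cut into slabs. At each level, the sets $U^g_t$ of different guides are disjoint.

\textbf{Arrows.} For distinct $x,y\in N_t\cap U^g_t$, draw an \textbf{arrow} $x\to y$ of level $t$ if
$$d(x,y)\leq j^4r_t\quad\text{and}\quad g(y)-g(x)\geq\theta^g_t(x)\,d(x,y),\quad\text{where }\theta^g_t=\frac{1+c^g_t/j}{100}.$$
By \eqref{claim}, this threshold lies in $[1/100,1/50]$. The order will respect all arrows. The threshold depends on the score in order to make the next lemma true.

\begin{lemma}[Fine arrows imply coarse arrows]\label{arrows}
Let $x_0\to\dots\to x_l$ be a path of arrows of level $t+1$, of length $\ell\in[j^2r_t,2j^2r_t]$. Then $p_t(x_0)\to p_t(x_l)$ is an arrow of level $t$.
\end{lemma}

\begin{proof}
The path has a single guide $g$. Along it $g$ increases by more than $r_t$, in increments of at most $j^4r_{t+1}$. So some $g(x_u)$ is within $j^4r_{t+1}$ of $r_t\z$, which forces $B(x_u,j^3r_t)\subset U^g_t$. Hence $p_t(x_0)$ and $p_t(x_l)$ lie in $U^g_t$, and $t$ is at least the birth level.

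Put $\theta=\theta^g_t(p_t(x_0))$ and $\Delta=g(x_l)-g(x_0)$. Rounding moves each endpoint by at most $r_t$, so it suffices to show that
$$\Delta\geq\theta\,d(x_0,x_l)+4r_t.$$
By the recursion for the score, each arrow of the path has slope at least $\theta-1/(100j)$. It has slope at least $\theta+1/(100j)$ if it starts in $A^g_{t+1}$.

Suppose the inequality fails. Then
$$\Big(\theta-\frac1{100j}\Big)\ell\leq\Delta<\theta\,d(x_0,x_l)+\frac{4\ell}{j^2}.$$
Together with the lower bound on each slope, this shows that the path is $O(1/j)$-straight for $g$, with slope $\theta\leq1/50$. By Lemma \ref{marking}, arrows that start in $A^g_{t+1}$ make up at least $90\%$ of its length. So $\Delta\geq\theta\ell+0.008\,\ell/j\geq\theta\ell+4r_t$, a contradiction.
\end{proof}

We now construct orders $\leq_t$ on $N_t$ that respect the arrows, starting at a level where $N_t$ is one point. Given $\leq_t$ and $x\in N_{t+1}$, put
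$$\pi(x)=\max{}_{\leq_t}\{p_t(y):\ y=x,\text{ or a path of level }t+1\text{ leads from }y\text{ to }x\}.$$
If the path from $y$ has length at least $j^2r_t$, then Lemma \ref{arrows} gives a later point of it with a larger value of $p_t$. Thus $d(x,\pi(x))\leq(j^2+1)r_t$. Also $x\to x'$ implies $\pi(x)\leq_t\pi(x')$. Order $N_{t+1}$ first by $\pi$, and inside each fiber in any way that respects the arrows. This is possible because $g$ increases along them.

For large $t$ we have $N_t=Y$ and the orders stop changing. Let $\leq$ be the final order. Composing the maps $\pi$ gives non-decreasing maps $\pi_t:Y\to N_t$ that move points by at most $2j^2r_t$. A \textbf{jump} of a set $S\subset Y$ is a pair $p<p'$ of consecutive points of $S$; it starts at $p$. We use only two properties of the order.
\begin{enumerate}
\item[(P1)] At most $\poly$ jumps of length greater than $4j^2r_t$ start in any ball of radius $r_{t-3}$. Indeed, such a jump has $\pi_t(p)<_t\pi_t(p')$, so different jumps have different points $\pi_t(p)$.
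\item[(P2)] Suppose that $B(\{x,y\},j^3r_t)\subset U^g_t$, that $j^3r_t\leq d(x,y)\leq j^4r_t/2$, and that $g(y)-g(x)\geq d(x,y)/30$. Then $x<y$, because $\pi_t(x)\to\pi_t(y)$.
\end{enumerate}

\section{Analyzing the competitive ratio of the order}\label{sec:analysis}

Let $S\subset Y$ have at most $n$ points, and fix a shortest path through it, of length $\ell=tsp(S)$. We show that $cost_{\leq}(S)\leq\poly\cdot\ell$.

A jump $p<p'$ has \textbf{level} $t$ if $j^5r_{t+2}<d(p,p')\leq j^5r_{t+1}$. Jumps of length at most $\ell/n$ contribute at most $\ell$, and we ignore them. For the others, the levels $t,t+1,t+2$ lie in the \textbf{window}
$$\{t:\ j^{-30}\ell/n\leq r_t\leq j^{30}\ell\},$$
which contains at most $T$ levels.

\subsection{Cutting the shortest path into arcs}

Put $R_t=j^3r_t$. Call an edge of the path \emph{$t$-long} if it is longer than $r_{t+1}$. Deleting the $t$-long edges splits the path into \emph{pieces}. Summing a geometric series for each edge gives
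\begin{equation}\label{pieces}
\sum_{t\text{ in the window}}R_t\cdot(\text{number of pieces at level }t)\leq\poly\cdot\ell.
\end{equation}

We define sets $S_t\subset S_{t+1}\subset S$, with $S_t=S$ for large $t$. On each piece of level $t$, let $z_0$ be its first point, and let $z_{i+1}$ be the first point of $S_{t+1}$ after $z_i$ with $d(z_i,z_{i+1})\geq R_t$, as long as one exists on the piece. The set $S_t$ consists of the ends of the pieces and every third point $z_i$. The residue modulo $3$ is chosen below.

The \textbf{$t$-arcs} are the subpaths between consecutive points of $S_t$. The \textbf{children} of a $t$-arc are the $(t+1)$-arcs inside it. By induction from large $t$, a $t$-arc that is not a $t$-long edge has diameter at most $6(R_t+7R_{t+1})\leq7R_t$. An arc from $z_{i-1}$ to $z_{i+2}$ is \textbf{full}, and its \textbf{middle} is the part from $z_i$ to $z_{i+1}$.

A point farther than $7R_t$ from the ends of its piece lies in a middle for at least one of the three residues. Choose the residue so that, among the jumps of level $t$ starting at such points, at least a third start in a middle. The jumps that start near the ends of pieces have total length at most $\poly\cdot\ell$, by (P1) and \eqref{pieces}. \emph{So it suffices to bound the total length, over all $t$, of the jumps of level $t$ that start in the middle of a full $t$-arc.}

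For an arc $I$, let $w(I)$ be the distance between its ends, and let $w^+(I)$ be the sum of $w$ over its children. By telescoping, the \textbf{excesses} $w^+(I)-w(I)$ of all arcs sum to at most $\ell$. Put $\zeta=j^{-100}$. A $t$-arc is \textbf{regular} if it is full and has excess at most $\zeta^2R_t$. In that case $2R_t\leq w(I)\leq7R_t$.

Give each $t$-arc in the window the \textbf{weight} $R_t$. Each piece contains at most two arcs that are not full. So by \eqref{pieces} and the bound on the excesses, the irregular arcs have total weight at most $\poly\cdot\ell$.

The \textbf{slope} of a guide $g$ on $I$ is its increment along $I$ divided by $w(I)$. The \textbf{chain} of a regular $t$-arc consists of its points in $S_{t+1}$. It has length at least $r_t$ and steps at most $\delta r_t$, as Lemma \ref{marking} requires. We call the arc $\kappa$-straight for $g$ if its chain is $\kappa$-straight with this slope.

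\begin{definition}
A regular $t$-arc $I$ is \textbf{guided} by $g$ if
\begin{itemize}
\item $g$ owns all of $B(I,j^5r_{t'}/2)$ at level $t'$, for $t'=t-1$ and $t'=t$, and
\item $I$ is $\zeta$-straight for $g$, with slope at least $1/20$ in absolute value.
\end{itemize}
It is \textbf{good} if in addition $B(I,j^4r_t)\subset U^g_t$.
\end{definition}

If an arc and one of its children are both guided, then they have the same guide.

\subsection{Almost all arcs are good}

\begin{lemma}\label{good}
The arcs in the window that are not good have total weight at most $\poly\cdot\ell$.
\end{lemma}

\begin{proof}
\textbf{A random descent.} Start from a regular arc $I_{t_0}$. Given $I_t$, choose a child $I_{t+1}$ with probability proportional to $w$. Let $x_t$ be the first point of $I_t$, so that $x_{t+1}$ is a random point of the chain of $I_t$. Put
$$\Pi_t=\prod_{t_0\leq t'<t}\frac{w^+(I_{t'})}{w(I_{t'})}.$$
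Stop at the first level $\tau$ at which $I_\tau$ is irregular, or $\Pi_\tau>1.01$, or $\tau$ is outside the window. An arc $I$ that can be reached at level $t$ is reached with probability $w(I)/(\Pi_t\,w(I_{t_0}))$.

Working from the top of the window, partition the regular arcs into trees, each consisting of the arcs that can be reached from its root before stopping. There are three kinds of roots. Those at the top level have $\sum w\leq\ell$. Those that are children of irregular arcs have $\sum w\leq\poly\cdot\ell$, since a long edge has no regular child. The others are arcs at which $\Pi$ exceeds $1.01$. Below a given tree, these have
$$\sum w\leq w(I_{t_0})\,\e[\Pi_\tau;\Pi_\tau>1.01]\leq101\,w(I_{t_0})\,\e[\Pi_\tau-1],$$
which is $101$ times the total excess of that tree. So all roots together have $\sum w\leq\poly\cdot\ell$. It now suffices to show that the expected number of levels $t<\tau$ at which $I_t$ is not good is at most $\poly$.

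For a fixed guide, $\Pi_t$ times its slope on $I_t$ is a martingale, bounded by $1.02$. If $I_t$ is not $\kappa$-straight, where $\kappa\geq\zeta$, then the next increment has conditional mean absolute value at least $\kappa/2$. Hence, conditionally on any initial part of the descent,
\begin{equation}\label{variation}
\e\,\#\{\text{later levels }t<\tau:\ I_t\text{ is not }\kappa\text{-straight}\}\leq5/\kappa^2.
\end{equation}

\textbf{Epochs.} Let $i(t)$ be the least $i$ with $\lambda_i(x_t)\leq r_{t-3}$. Since $d(x_t,x_{t+1})\leq7R_t$, it is non-decreasing. An \emph{epoch} is a maximal run of levels $t<\tau$ on which $i(t)$ is constant.

\textbf{Claim 1.} \emph{The expected number of epochs is at most $3$.}

Suppose an epoch begins at level $s>t_0$, and let $i=i(s-1)$. Then $r_{s-3}<\lambda_i(x_s)\leq2r_{s-4}$. By \eqref{birth}, the guide $g=(p_s(x_s),s)$ is in generation $i+1$, and $i(s)=i+1$. We show that this epoch is the last with conditional probability at least $1/2$.

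The slope of $g$ on $I_s$ is at least $0.99$. By optional stopping, with probability at least $0.9$ the martingale never drops below $0.6$, and then the slope stays above $1/2$. By \eqref{variation}, with probability at least $0.9$ at most $j/4$ levels fail to be $\xi$-straight.

For $s\leq t<\tau$, put $X_t=1$ if $I_t$ is $\xi$-straight with slope at least $1/2$ and $B(x_{t+1},\delta r_t)$ meets $A^g_{t+1}$. Put $X_t=-1$ in all other cases. By Lemma \ref{marking}, the conditional mean of $2^{X_t}$ is at most $0.65$. The maximal inequality and a union bound over the starting level show that, with probability at least $1-T2^{-j/2}\geq0.9$, every sum of consecutive $X_t$ is less than $j/2$.

Suppose all three events occur. Let $s\leq t<\tau$ and $y\in B(I_t,j^5r_t)$. Unrolling the recursion writes $c^g_t(y)$ as a sum of signs over consecutive levels $l\in(s,t]$. The sign at level $l$ is $+$ only if $A^g_l$ contains a point within $3j^5r_l\leq\delta r_{l-1}$ of $x_l$. Then either $X_{l-1}=1$ or $I_{l-1}$ is not $\xi$-straight. So $c^g_t(y)\leq j/2+2\cdot j/4=j$. It follows that $x_t\in F^g_t$ and $\lambda_{i+1}(x_t)\leq r_t$ for all $s\leq t<\tau$. So the epoch is the last.

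\textbf{Claim 2.} \emph{Conditionally on its beginning, an epoch contains in expectation at most $\poly$ levels at which $I_t$ is not guided.}

Let the epoch begin at level $s$, and let $i=i(s)$. Call a guide of generation $i$ \emph{relevant} if $\lambda^g(x_s)\leq r_{s-2}$. By \eqref{claim}, no other guide of generation at most $i$ claims a point of $B(I_s,j^5r_{t'}/2)$ at any level $t'\geq s-1$.

There are at most $\poly$ relevant guides, and all are born by level $s+2$. This is clear if $i=0$. Otherwise, let $(q,b)$ be relevant. Then
$$d(q,x_s)\leq r_{b-1}+r_{s-2}\leq j^{-10}\big(\lambda_{i-1}(q)+\lambda_{i-1}(x_s)\big).$$
So $\lambda_{i-1}(q)$ and $\lambda_{i-1}(x_s)>r_{s-3}$ agree up to a factor of $2$. This leaves $O(1)$ values of $b$, all at most $s+2$. For each of them $d(q,x_s)\leq r_{b-5}$, which leaves $\poly$ points $q\in N_b$.

Let $z$ be the first point of the last arc of the epoch. Discard the first $4j+3$ levels of the epoch and the last $3$. For each relevant $g$, discard the levels $t$ with $r_t<\lambda^g(z)\leq r_{t-2}$. Also discard each level that is not $\zeta$-straight for some relevant guide, together with the next $4j$ levels. By \eqref{variation}, we discard at most $\poly$ levels in expectation.

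At a remaining level $t$ we have $\lambda_i(z)\leq r_t$. Let $g$ be the first guide of generation $i$ with $\lambda^g(z)\leq r_t$. It is relevant, and it claims both neighborhoods in the definition of a guided arc. Every earlier relevant guide $g'$ has $\lambda^{g'}(z)>r_{t-2}$, so by \eqref{claim} it claims none of these points. Thus $g$ owns them, and in particular $c^g_t(x_t)\leq j$.

So $I_t$ is guided unless the slope of $g$ is less than $1/20$ in absolute value. Suppose it is. The slope changes by $O(j^{10}\zeta)$ from a $\zeta$-straight arc to a regular child. Hence the previous $4j$ arcs are all $\xi$-straight, with slope at most $1/10$ in absolute value. Put $X'_l=-1$ if $I_l$ has these two properties and $B(x_{l+1},\delta r_l)\not\subset A^g_{l+1}$. Put $X'_l=1$ in all other cases. Since $x_t\in B(x_{l+1},\delta r_l)$ for $l<t$, we get
$$j\geq c^g_t(x_t)\geq X'_{t-4j}+\dots+X'_{t-1}.$$
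By Lemma \ref{marking}, the conditional mean of $2^{-X'_l}$ is at most $0.65$. So for fixed $g$ and $t$, this sum is at most $j$ with probability at most $2^j(0.65)^{4j}\leq2^{-j}$. Summing over the relevant guides and the $T$ levels proves the claim.

\textbf{From guided to good.} A guided child of a good arc is good, by the second condition in the definition of $U^g_{t+1}$. So each run of guided arcs that are not good begins at the root or just after an arc that is not guided.

Let $I_t$ be guided by $g$. Along its chain, $g$ is an affine function of arclength up to an error of $r_{t+1}$, and it varies by at least $j^3r_t/20$. Hence with probability at least $1/2$ we have $\dist(g(x_{t+1}),r_t\z)>3j^4r_{t+1}$. In that case $I_{t+1}$ is good if it is guided, by the first condition in the definition of $U^g_{t+1}$. So each run has expected length at most $2$. Together with Claims 1 and 2, this proves the lemma.
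\end{proof}

\subsection{Counting the jumps}

Call an arc \textbf{very good} if it, its children and its grandchildren are all good. By Lemma \ref{good} and (P1), the jumps of level $t$ that start in the middle of a full $t$-arc that is not very good have total length at most $\poly\cdot\ell$, summed over $t$.

It remains to consider a jump $p<p'$ of level $t$, with $p$ in the middle of a very good $t$-arc $I$. Let $g$ be the guide of $I$ and $\theta$ its slope. Write $r=r_{t+2}$ and $R=R_{t+2}$.

\textbf{The jump must leave the arc.} Let $y_0,y_1,\dots$ be the points of $S_{t+2}$ on $I$, and let $a_u$ be the length of this chain up to $y_u$. Its steps are at most $7R$. Regularity and straightness of $I$ and its children give, for $u<v$,
$$|d(y_u,y_v)-(a_v-a_u)|\leq r,\qquad|g(y_v)-g(y_u)-\theta(a_v-a_u)|\leq r.$$
Say that $\theta>0$; the other case is symmetric. Let $x\in B(y_u,10R)$ and $x'\in B(y_v,10R)$. If $10^4R\leq a_v-a_u\leq3\cdot10^4R$, then (P2) at level $t+2$ gives $x<x'$. By transitivity, the same holds whenever $a_v-a_u\geq10^4R$.

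The point $p$ is within $7R$ of some $y_u$. Suppose $p'$ were within $10R$ of some $y_v$. Since $d(p,p')>j^2R$, a point of the chain about halfway between $y_u$ and $y_v$ would lie strictly between $p$ and $p'$ in the order. This is impossible, as that point belongs to $S$. Hence $d(p',I)>3R$.

\textbf{Such jumps are rare.} Embed $S$ isometrically in a normed space, and let $\Gamma$ be the shortest path drawn with straight segments. Let $H_t$ be the infimum of $\sum\diam E$ over finite covers of $\Gamma$ by sets $E$ of diameter at most $r_t$. Then $H_t$ is non-decreasing in $t$, and $0\leq H_t\leq\ell$. In any cover, the sets that meet a connected subset of $\Gamma$ have total diameter at least the diameter of that subset.

Let $\Gamma_I$ be the part of $\Gamma$ corresponding to $I$. Let $\Gamma'$ be a connected part of $\Gamma$, of diameter at least $R$, that stays within distance $R$ of $p'$. The edges of $I$ have length at most $r_{t+3}$, so $\Gamma_I$ and $\Gamma'$ are more than $R$ apart. Since $p$ is in the middle of the regular arc $I$, every point of $\Gamma_I$ is within $w(I)-R_t/2$ of $p$. Every point of $\Gamma'$ is within $R_t/2$ of $p$. Thus $\diam(\Gamma_I\cup\Gamma')=\diam\Gamma_I$.

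Take a cover of $\Gamma$ by sets of diameter at most $r$. Those that meet $\Gamma_I\cup\Gamma'$ have total diameter at least $\diam\Gamma_I+R$. Their union has diameter at most $\diam\Gamma_I+2r\leq r_{t-1}$. Replacing them by their union therefore saves at least $R/2$, and gives a cover that is allowed in the definition of $H_{t-1}$.

We can do this simultaneously for any family of such jumps whose starting points are $r_{t-1}$-separated. By (P1), the total length of these jumps of level $t$ is at most $\poly\cdot(H_{t+2}-H_{t-1})$. The sum over $t$ telescopes, and is at most $\poly\cdot\ell$.

We conclude that $cost_{\leq}(S)\leq j^{O(1)}tsp(S)$, where $j=O(\log\log n)$. This completes \textbf{CASE B} and the proof of Theorem \ref{main}.

\section{Remarks}

\subsection{The obstruction is not topological}

Give the square the doubling metric $|x-x'|+|y-y'|^{1/2}$. All points reached from a given point in $2q$ steps of length at most $s$ lie within $\sqrt{2q}\,s$ of a horizontal segment of length $4qs$. So a $\sqrt q\,s$-separated set of them has $O(\sqrt q)$ points. Two flows would give $\gtrsim q$ such points, as in Lemma \ref{directions}. Hence this space falls under (B), although it is homeomorphic to the square and has Assouad dimension $3$.

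\subsection{What the proof leaves undecided}\label{open}

The order in (B) depends on $n$, through the threshold $j$ at which a guide is abandoned. We have not decided whether the bound in (B) can be replaced by a constant, or whether it can be achieved by a single order. In particular, we show that two flows are necessary for a lower bound $(\log n)^{\eps}$ that is uniform in the order. We do not show that they are necessary for a bound whose constant depends on the order.

In (A), the constant $c$ comes from a proof by contradiction and is not explicit. For orders that may depend on $n$, our argument places $\rho_n(\M)$ between $\sqrt{\log n}$ and $\log n$, but does not determine its growth.

\begin{thebibliography}{JLN{\etalchar{+}}05}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ACP05]{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, EMS, 2005.

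\bibitem[AK00]{AK} L. Ambrosio and B. Kirchheim, \emph{Rectifiable sets in metric and Banach spaces}, Math. Ann. 318 (2000).

\bibitem[Bat15]{Ba1} D. Bate, \emph{Structure of measures in Lipschitz differentiability spaces}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Bat20]{Ba2} D. Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020).

\bibitem[BG89]{BG} D. Bertsimas and M. Grigni, \emph{Worst-case examples for the spacefilling curve heuristic for the Euclidean traveling salesman problem}, Oper. Res. Lett. 8 (1989).

\bibitem[CKN11]{CKN} J. Cheeger, B. Kleiner and A. Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. 207 (2011).

\bibitem[CS17]{CS} G. Christodoulou and A. Sgouritsa, \emph{An improved upper bound for the universal TSP on the grid}, SODA 2017.

\bibitem[DES25]{DES} G. C. David, S. Eriksson-Bique and R. Schul, \emph{Coarse and pointwise tangent fields}, arXiv:2508.04653.

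\bibitem[DS93]{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[EM20]{EaM} P. Eades and J. Mestre, \emph{An optimal lower bound for hierarchical universal solutions for TSP on the plane}, COCOON 2020.

\bibitem[EM23a]{EM2} A. Erschler and I. Mitrofanov, \emph{Assouad--Nagata dimension and gap for ordered metric spaces}, Comment. Math. Helv. 98 (2023).

\bibitem[EM23b]{EM1} A. Erschler and I. Mitrofanov, \emph{Spaces that can be ordered effectively: virtually free groups and hyperbolicity}, arXiv:2011.01732.

\bibitem[GKL03]{GKL} A. Gupta, R. Krauthgamer and J. R. Lee, \emph{Bounded geometries, fractals, and low-distortion embeddings}, FOCS 2003.

\bibitem[Gro81]{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem[HKL06]{HKL} M. T. Hajiaghayi, R. Kleinberg and T. Leighton, \emph{Improved lower and upper bounds for universal TSP in planar metrics}, SODA 2006.

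\bibitem[JLNRS05]{JLNRS} L. Jia, G. Lin, G. Noubir, R. Rajaraman and R. Sundaram, \emph{Universal approximations for TSP, Steiner tree, and set cover}, STOC 2005.

\bibitem[Jon90]{Jo} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).

\bibitem[Kra24]{Kr} C. Kravaris, \emph{Lower bounds for the universal TSP on the plane}, arXiv:2412.16448.

\bibitem[Pag54]{Pa} E. S. Page, \emph{Continuous inspection schemes}, Biometrika 41 (1954).

\bibitem[PB89]{PB} L. K. Platzman and J. J. Bartholdi III, \emph{Spacefilling curves and the planar travelling salesman problem}, J. ACM 36 (1989).

\bibitem[Sch16]{Sc} A. Schioppa, \emph{Derivations and Alberti representations}, Adv. Math. 293 (2016).

\end{thebibliography}

\end{document}
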